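\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Ao}{\mathring{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\DeclarePairedDelimiter{\abs}{|}{|}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\allowdisplaybreaks

\title[Nearly umbilical submanifolds without convexity]{$W^{2,p}$-estimates for nearly umbilical submanifolds without convexity}
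\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a closed, connected, immersed submanifold of $\R^m$ of dimension $n\ge2$ and normalized volume, and let $\Ao$ be its traceless second fundamental form. For $p\in(1,\infty)$ we prove that if $\Ao$ is small in $L^{\max\{n,p\}}$, then the $W^{2,p}$-distance of $\Sigma$ from a round sphere is at most $C\norm{\Ao}_{L^p}$. We assume neither convexity nor a bound on the curvature, and the critical exponent $n$ cannot be lowered. As a consequence, the inequality of De Lellis and M\"uller holds in every dimension for all $p\in[n,\infty)$, and it fails for $p<n$. The main tool is a construction of bi-Lipschitz $W^{2,n}$ charts on submanifolds whose second fundamental form is small in $L^n$.
\end{abstract}

\maketitle

\section{Introduction}

A point of a hypersurface is umbilical when all principal curvatures agree there. Round spheres are the only closed, connected hypersurfaces made of such points. For surfaces in $\R^3$, De Lellis and M\"uller \cite{DM1} turned this fact into the estimate
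\[
\min_{\lambda\in\R}\norm{A-\lambda g}_{L^2}\le C\norm{\Ao}_{L^2},
\]
where $A$ is the scalar second fundamental form and $\Ao$ its traceless part. When the right-hand side is small, they also bounded by it the $W^{2,2}$-distance from a sphere and, in \cite{DM2}, the uniform distance of the metric from the round one. Lamm and Sch\"atzle \cite{LS} treated surfaces of any codimension.

In dimension $n\ge3$ the known results need further hypotheses. Perez \cite{Perez} obtained $L^p$ versions of the inequality for $p>n$ under a bound on $\norm{A}_{L^p}$, and for convex hypersurfaces. Gioffr\`e \cite{Gio} proved the $W^{2,p}$-estimate for convex hypersurfaces and all $p\in(1,\infty)$. De Rosa and Gioffr\`e \cite{DG2} replaced convexity, for $p>n$, by a bound $\norm{A}_{L^p}\le c_0$ on which their constants depend. They describe $p\le n$ as the range where bubbling may occur. We show that the bound on $A$ is unnecessary and that there is no bubbling at $p=n$, in any codimension. In the statements we write:
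\begin{center}
\begin{tabular}{ll}
$F$ & smooth immersion of a connected $n$-manifold $\Sigma$ in $\R^m$, $m>n\ge2$.\\
$g$ & metric induced by $F$, always assumed complete.\\
$A$, $H$, $\Ao$ & $A=\nabla^2F$ (vector valued), $H=\frac1n\tr_gA$, $\Ao=A-Hg$.\\
$\Sn$, $\sigma$ & unit sphere of $\R^{n+1}\times\{0\}\subset\R^m$ and its metric.\\
$B(x,r)$, $\B_r$ & geodesic ball in $\Sigma$, ball about $0$ in $\R^n$.\\
$a\lesssim b$ & $a\le Cb$, with $C$ depending on $n$, $m$ and the exponents.
\end{tabular}
\end{center}
Given $p\in(1,\infty)$ we put $q:=\max\{n,p\}$. We call $F$ \emph{$\delta$-admissible} if $\Sigma$ is closed and
\[
\Vol(\Sigma)=\Vol(\Sn),\qquad \norm{\Ao}_{L^q(\Sigma)}\le\delta .
\]

\begin{teo}\label{Main}
For every $p\in(1,\infty)$ there is $\delta=\delta(n,m,p)>0$ such that the following holds. If $F$ is $\delta$-admissible, there are a smooth diffeomorphism $\Phi\colon\Sn\to\Sigma$ and a rigid motion $T$ of $\R^m$ such that $\psi:=T\circ F\circ\Phi$ satisfies
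\begin{align}
\norm{\psi-\id}_{W^{2,p}_\sigma(\Sn)}+\norm{\Phi^*g-\sigma}_{W^{1,p}_\sigma(\Sn)}&\lesssim\norm{\Ao}_{L^p(\Sigma)},\label{MainOne}\\
\norm{\Phi^*g-\sigma}_{L^\infty(\Sn)}&\lesssim\norm{\Ao}_{L^q(\Sigma)}.\label{MainTwo}
\end{align}
\end{teo}

For hypersurfaces the orthogonal part of $T$ can be absorbed in $\Phi$. Thus, for $p\ge n$, theorem \ref{Main} gives the estimate of \cite{Gio} with the convexity assumption deleted. For $p<n$ that statement is false, and $q$ cannot be lowered (remark \ref{Sharp}). In this range our theorem complements the convex one but does not contain it. For the curvature itself no smallness is needed.

\begin{teo}\label{Osc}
Let $p\in[n,\infty)$ and let $\Sigma$ be closed. Then
\[
\min_{\lambda\ge0}\norm[\big]{\abs H-\lambda}_{L^p(\Sigma)}\lesssim\norm{\Ao}_{L^p(\Sigma)} .
\]
If $m=n+1$ and $\nu$ is a continuous unit normal, then
\[
\min_{\lambda\in\R}\norm{A\cdot\nu-\lambda g}_{L^p(\Sigma)}\lesssim\norm{\Ao}_{L^p(\Sigma)} .
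\]
\end{teo}

At the critical exponent $\Sigma$ need not be a Lipschitz graph at any controlled scale, so the first problem is to find coordinates. For $n=2$ they are due to Toro \cite{Toro} and M\"uller and \v Sver\'ak \cite{MS}; see also H\'elein \cite{Hel}. In higher dimensions Martino and Rivi\`ere \cite{MR1,MR2} obtain coordinates under stronger assumptions, which place $A$ in the Lorentz space $L^{n,2}$. They point out in \cite{MR2} that the case $A\in L^n$ is open. We prove:

\begin{teo}\label{Charts}
There are $\eps_0,C_0>0$, depending on $n$ and $m$, with the following property. If $\eps:=\norm{A}_{L^n(B(x,6r))}\le\eps_0$, there is a smooth embedding $\varphi\colon\B_r\to\Sigma$ with $\varphi(0)=x$ and
\[
\norm{\varphi^*g-I}_{L^\infty(\B_r)}+\norm{D^2(F\circ\varphi)}_{L^n(\B_r)}\le C_0\eps .
\]
Moreover $F\circ\varphi$ is $(1+C_0\eps)$-bi-Lipschitz for the Euclidean distances.
\end{teo}

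\begin{cor}\label{Graphs}
The graph of a function in $W^{2,n}_{\rm loc}(\R^n)$ is locally bi-Lipschitz equivalent to a ball of $\R^n$.
\end{cor}

The proof has three parts. First we bound $\norm A_{L^p}$ by counting critical points of distance functions. This is a weighted form of the method of Chern and Lashof \cite{CL}, used for integral pinching by Shiohama and Xu \cite{SX}. Then we turn a moving frame into coordinates, as in \cite{Hel,MR1}. The new point is to replace the linear Hodge decomposition by the bounded solutions of Bourgain and Brezis \cite{BB}, which make up for the failure of $W^{1,n}\subset L^\infty$. Finally we estimate $H$ in these coordinates and patch the local estimates, as in \cite{Perez,Gio}.

\subsection*{Notation}
The following symbols are also used.
\begin{center}
\begin{tabular}{ll}
$\nabla$, $D$ & Levi-Civita connection of $g$, derivative in coordinates.\\
$\cG$ & manifold of orthogonal projections of $\R^m$ of rank $n$.\\
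$P\colon\Sigma\to\cG$ & projection on the tangent plane.\\
$a\odot b$ & $a\otimes b+b\otimes a$.\\
$\delta_s$ & $\norm{\Ao}_{L^s(\Sigma)}$; note that $\delta_n$ is scale invariant.\\
$p^*$ & $np/(n-p)$ for $p<n$, and $n^*=\infty$.\\
$\cM$, $\rho_t$ & maximal function, standard mollifier supported in $\B_t$.
\end{tabular}
\end{center}
Sobolev norms on $\Sigma$ are defined through $\nabla$. In an orthonormal frame
\begin{equation}\label{dP}
\nabla_iP=\sum_jA_{ij}\odot\nabla_jF,\qquad\abs{\nabla P}=\sqrt2\,\abs A .
\end{equation}

\section{Proof of the main theorem}

An \emph{$(r,\eps)$-chart at $x$} is a smooth embedding $\varphi\colon\B_r\to\Sigma$ such that $\varphi(0)=x$ and
\[
\norm{\varphi^*g-I}_{L^\infty(\B_r)}+\norm{D^2(F\circ\varphi)}_{L^n(\B_r)}\le\eps .
\]
A subset of $\Sigma$ is \emph{$(r,\eps)$-regular} if there is such a chart at each of its points. A dilation of $F$ rescales $r$ and leaves $\eps$ unchanged. The three parts of the proof are the following propositions.

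\begin{prop}\label{Total}
Let $\Sigma$ be closed, let $d_F$ be the diameter of $F(\Sigma)$ and let $p\in[n,\infty)$. Then
\[
\int_\Sigma\abs A^p\lesssim\int_\Sigma\abs{\Ao}^p+d_F^{\,n-p}.
\]
\end{prop}

\begin{prop}\label{Straight}
Given $L\ge1$ and $\Lambda\ge0$ there is $\bar\eta=\bar\eta(n,m,L,\Lambda)>0$ with the following property. Put $\Omega_j:=B(x_0,L+j)$ and assume that $\Omega_3$ is $(1,\frac1{10})$-regular. Let $Q\colon\Omega_5\to\cG$ be smooth with $\abs{\nabla Q}\le\Lambda$, and set $\eta_p:=\norm{P-Q}_{W^{1,p}(\Omega_5)}$. If $\eta_n\le\bar\eta$, there are smooth maps $R\colon\Omega_0\to SO(m)$ and $v\colon\Omega_0\to\R^m$ such that $RPR^{-1}=Q$ and, on $\Omega_0$,
\begin{align}
\norm{R-I}_{W^{1,p}}&\lesssim\eta_p\qquad(1<p<\infty),\label{StrR}\\
\norm{v-F}_{L^\infty}+\norm{dv-R\,dF}_{L^\infty}&\lesssim\eta_n,\label{StrInf}\\
\norm{v-F}_{W^{2,p}}&\lesssim\eta_p\qquad(1<p\le n).\label{StrW}
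\end{align}
The constants depend also on $L$ and $\Lambda$.
\end{prop}

\begin{prop}\label{Mean}
For every $p\in(1,\infty)$ there are $\bar\delta,r_0>0$, depending on $n,m,p$, with the following property. Let $\Sigma$ be closed, with $\delta_n\le\bar\delta$ and
\begin{equation}\label{Norm}
\fint_\Sigma F=0,\qquad\fint_\Sigma\abs F^2=1 .
\end{equation}
Then $\Sigma$ is $(r_0,\frac1{10})$-regular, its intrinsic diameter is at most $1/r_0$, and
\[
\norm{H+F}_{L^s(\Sigma)}\lesssim\delta_s\qquad\text{for }s\in\{n,p\}.
\]
\end{prop}

We now deduce theorems \ref{Main} and \ref{Osc}.

\begin{proof}[Proof of theorem \ref{Main}]
By H\"older's inequality $\delta_n\lesssim\delta$. We translate and dilate $F$ so that \eqref{Norm} holds, and apply proposition \ref{Mean}. By lemma \ref{Atlas} below, $\Sigma$ is covered by a bounded number of charts of radius $r_0$. Hence $\abs F\lesssim1$, the volume is bounded above and below, and the Poincar\'e and Sobolev inequalities hold with controlled constants. In particular the dilation factor is bounded above and below, and still $\delta_q\lesssim\delta$. Throughout, $s\in\{n,p\}$.

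\emph{Step 1: the comparison sphere.} This step uses only the smallness of $\delta_n$. The tensor $E:=A+Fg$ satisfies $\norm E_{L^s}\lesssim\delta_s$. Put $U:=P+F\otimes F$ and let $\bar U$ be its mean. By \eqref{dP}, $\nabla_iU=\sum_jE_{ij}\odot\nabla_jF$, so
\[
\norm{U-\bar U}_{W^{1,s}}\lesssim\delta_s .
\]
We have $\tr\bar U=n+1$ and $f_1:=\abs F^2-1=\tr(U-\bar U)$. Since $\nabla^2f_1=-2f_1g+2F\cdot E$, we get $\norm{f_1}_{W^{2,s}}\lesssim\delta_s$. Next,
\[
U^2-U=PF\odot F+f_1\,F\otimes F,\qquad\abs{PF}=\tfrac12\abs{\nabla f_1},
\]
whence $\abs{\bar U^2-\bar U}\lesssim\delta_s$. As $\delta_n$ is small, exactly $n+1$ eigenvalues of $\bar U$ are near $1$ and the others are near $0$. The spectral projection $\Pi$ belonging to the former satisfies $\abs{\bar U-\Pi}\lesssim\delta_s$. After a rotation, $\Pi$ is the projection on $\R^{n+1}\times\{0\}$. For $f_2:=(I-\Pi)F$ we compute
\begin{gather*}
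f_2=(U-\Pi)F-PF-f_1F,\qquad\nabla_if_2=(U-\Pi)\nabla_iF-\tfrac12F\,\nabla_if_1,\\
\nabla^2f_2=-f_2\,g+(I-\Pi)E .
\end{gather*}
Thus $\norm{f_2}_{W^{2,s}}\lesssim\delta_s$. In particular $\abs{f_1}+\abs{f_2}\lesssim\delta_n$ everywhere, and $F$ takes values near $\Sn$.

We will use a consequence of the Leibniz rule. Let $G$ be a fixed smooth function, and let $z$ take values in a fixed compact subset of its domain. Suppose that $\abs{\nabla z}\lesssim1$ and $\abs{\nabla^2z}\lesssim1+e$, with $\norm e_{L^s}\lesssim\delta_s$. Then
\begin{equation}\label{Leib}
\abs f\lesssim1,\quad\norm f_{W^{2,s}}\lesssim\delta_s\quad\Longrightarrow\quad\norm{G(z)f}_{W^{2,s}}\lesssim\delta_s .
\end{equation}

Let $\pi(y):=\Pi y/\abs{\Pi y}$ and $u:=\pi\circ F$. From
\[
y-\pi(y)=(I-\Pi)y+\frac{\abs y^2-1-y\cdot(I-\Pi)y}{\abs{\Pi y}(1+\abs{\Pi y})}\,\Pi y
\]
and \eqref{Leib} with $z=F$ we obtain
\begin{equation}\label{Fu}
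\norm{F-u}_{W^{2,s}}\lesssim\delta_s,\qquad\norm{F-u}_{L^\infty}\lesssim\delta_n .
\end{equation}
Let $Q:=\Pi-u\otimes u=D\pi(u)$ be the projection on $T_u\Sn$. Then $\abs{\nabla Q}\lesssim1$, and
\[
P-Q=(U-\Pi)-(F\otimes F-u\otimes u)
\]
has $W^{1,s}$-norm $\lesssim\delta_s$. Proposition \ref{Straight}, applied after a dilation by $1/r_0$, gives $R$ and $v$ on all of $\Sigma$, with
\begin{equation}\label{Rglob}
RPR^{-1}=Q,\qquad\norm{R-I}_{W^{1,s}}\lesssim\delta_s .
\end{equation}

\emph{Step 2: the parametrization.} If $p>n$ we replace $v$ by $F$ and note that $\abs{R-I}\lesssim\delta_p$ by Morrey's inequality. In all cases,
\[
\norm{v-F}_{L^\infty}+\norm{dv-R\,dF}_{L^\infty}\lesssim\delta_q,\qquad\norm{v-F}_{W^{2,p}}\lesssim\delta_p .
\]
Define $w:=\pi\circ v\colon\Sigma\to\Sn$. Since $\abs{D\pi(v)-Q}\lesssim\delta_q$ and $QR\,dF=R\,dF$, we have $\abs{dw-R\,dF}\lesssim\delta_q$. So $\tilde g:=w^*\sigma$ satisfies
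\[
\norm{\tilde g-g}_{L^\infty}\lesssim\delta_q .
\]
For small $\delta$ the map $w$ is therefore a covering of $\Sn$. As $n\ge2$, it is a diffeomorphism. We set $\Phi:=w^{-1}$, and \eqref{MainTwo} holds.

\emph{Step 3: the $W^{2,p}$-estimate.} Write $\pi(v)-\pi(F)=G(v,F)(v-F)$, with $G$ smooth. Then \eqref{Leib} and \eqref{Fu} give $\norm{w-F}_{W^{2,p}}\lesssim\delta_p$. It remains to pass from $\nabla$ to the connection $\tilde\nabla=\nabla+S$ of $\tilde g$. Since $\tilde\nabla^2w=-w\tilde g$,
\[
dw\circ S=\nabla^2w+w\tilde g=\nabla^2(w-F)+E+(w\tilde g-Fg).
\]
Moreover $\abs{\tilde g-g}\lesssim\abs{d(w-F)}\lesssim1$. Hence $\norm S_{L^p}\lesssim\delta_p$, and
\[
\tilde\nabla^2(F-w)=\nabla^2(F-w)-d(F-w)\circ S
\]
has $L^p$-norm $\lesssim\delta_p$. This says that $\psi=F\circ\Phi$ satisfies $\norm{\psi-\id}_{W^{2,p}_\sigma}\lesssim\delta_p$. As $d\psi$ is bounded, also $\norm{\Phi^*g-\sigma}_{W^{1,p}_\sigma}\lesssim\delta_p$.

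Finally $\abs{\Vol(\Sigma)-\Vol(\Sn)}\lesssim\delta_p$. The dilation that restores the original volume thus has factor $1+O(\delta_p)$, and it preserves \eqref{MainOne} and \eqref{MainTwo}.
\end{proof}

\begin{proof}[Proof of theorem \ref{Osc}]
Both inequalities are scale invariant. Let $\delta_*>0$ be so small that step 1 above applies when $\delta_n\le\delta_*$.

If $\delta_n\le\delta_*$, assume \eqref{Norm}. By step 1, $\norm{A+ug}_{L^p}\lesssim\delta_p$, which gives the first inequality with $\lambda=1$. If $m=n+1$, then $R\nu=\pm u$ with a constant sign. So \eqref{Rglob} gives $\norm{\nu\mp u}_{L^p}\lesssim\delta_p$, and the second inequality follows.

If $\delta_n>\delta_*$, we take $\lambda=0$. From $\Delta F=nH$ we get
\[
\Vol(\Sigma)=-\int_\Sigma H\cdot(F-F(x_0))\le d_F\int_\Sigma\abs H .
\]
By H\"older's inequality and proposition \ref{Total} with exponent $n$,
\[
d_F^{-n}\le\fint\abs H^n\lesssim\fint\abs{\Ao}^n .
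\]
Therefore
\[
d_F^{\,n-p}\lesssim\Big(\fint\abs{\Ao}^n\Big)^{\frac pn-1}\le\delta_*^{-n}\Vol(\Sigma)\Big(\fint\abs{\Ao}^n\Big)^{\frac pn}\lesssim\int\abs{\Ao}^p ,
\]
and proposition \ref{Total} yields $\norm A_{L^p}\lesssim\delta_p$.
\end{proof}

\begin{rem}\label{Sharp}
The exponent $n$ is optimal, by the usual neck construction (compare \cite{Perez} and \cite[Appendix A]{DG1}). Take two spheres in $\R^{n+1}$ with radii $a$ and $2a$ and total volume $\Vol(\Sn)$, at distance $t$ from each other. After a dilation by $1/t$ about the gap they converge smoothly to two parallel planes. They can thus be joined by a neck of volume $O(t^n)$ on which $\abs A\lesssim1/t$. This gives embedded spheres with $\delta_s^s\lesssim t^{n-s}\to0$ for every $s<n$.

Since $\abs H$ takes two different values on sets of definite volume, theorem \ref{Osc} fails for $p<n$. Theorem \ref{Main} fails if $p<n$ and $q$ is replaced by an exponent in $[p,n)$. Indeed, in the limit \eqref{MainOne} would place $\Sn$ inside the union of two spheres of smaller radius.
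\end{rem}

\section{Proofs of the propositions}

We begin with some elementary properties of charts, proved in section \ref{Comp}. Inside a chart we omit the composition with $\varphi$. We fix $\tau:=1/(20\sqrt n)$.

\begin{lemma}\label{Atlas}
Let $\eps\le\frac1{10}$ and let $\varphi$ be a $(1,\eps)$-chart at $x$.
\begin{enumerate}
\item[(a)] We have $B(x,0.9r)\subset\varphi(\B_r)\subset B(x,1.1r)$ for $r\le1$, and the Christoffel symbols satisfy $\norm\Gamma_{L^n(\B_1)}\lesssim1$.
\item[(b)] Let $J\subset\B_1$ be a cube of side $r$, or the intersection of $\B_1$ with a ball of radius $r\le2$ centred in $\B_1$. Put $\theta_J:=\fint_JDF$. For every $t\in[1,\infty)$,
\[
\Big(\fint_J\abs{DF-\theta_J}^t\Big)^{1/t}+\frac1r\osc_{y\in J}(F(y)-\theta_Jy)+\abs{\theta_J^T\theta_J-I}\lesssim\eps .
\]
In particular $F\circ\varphi$ is $(1+C\eps)$-bi-Lipschitz if $\eps$ is small.
\item[(c)] Let $\Omega=B(x_0,L)$ be $(1,\eps)$-regular. There are at most $C(n,L)$ points $x_a\in\Omega$ such that the balls $B(x_a,\tau)$ cover $\Omega$. Any two of them are joined by a chain of points $x_a$ with steps of length at most $3\tau$. If $\varphi_a$ is a $(1,\eps)$-chart at $x_a$, there are smooth $\chi_a\ge0$, supported in $\varphi_a(\B_{1/4})$, with $\abs{\nabla\chi_a}\le C(n,L)$ and $\sum_a\chi_a=1$ on $\Omega$. Finally, for $1\le s<\infty$,
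\[
\min_c\norm{f-c}_{L^s(\Omega)}\le C(n,s,L)\norm{\nabla f}_{L^s(B(x_0,L+2))}.
\]
\end{enumerate}
\end{lemma}

\subsection{Proof of proposition \ref{Total}}
Let first $p>n$ and put $\alpha:=p+m-n$. For almost every $a\in\R^m$ we have $a\notin F(\Sigma)$, and $\frac12\abs{F-a}^2$ is a Morse function \cite[\S6]{Mil}. A point $x$ is critical exactly when $a=F(x)+r\xi$, with $r>0$ and $\xi$ a unit normal at $x$. The Hessian then has eigenvalues $1-rk_i$, where $k_1\le\dots\le k_n$ are the eigenvalues of $A\cdot\xi$. So the index is $n$ if $1/r<k_1$, and it is $n-1$ if $k_1<1/r<k_2$.

Let $\mu_j(\varrho)$ be the number of critical points of index $j$ with $r<\varrho$. For a regular value $\varrho$, the Morse inequalities bound $\mu_n(\varrho)-\mu_{n-1}(\varrho)$ by the $n$-th Betti number modulo $2$ of $\{\abs{F-a}\le\varrho\}$. As $\Sigma$ is connected, this number is $1$ if the set is all of $\Sigma$, and $0$ otherwise. Integrating against $\alpha\varrho^{-\alpha-1}d\varrho$ we find
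\begin{equation}\label{Morse}
\sum_{\text{index }n}r^{-\alpha}\le\sum_{\text{index }n-1}r^{-\alpha}+\big(\max_\Sigma\abs{F-a}\big)^{-\alpha}.
\end{equation}

We integrate \eqref{Morse} in $a$. The map $(x,\xi,r)\mapsto F(x)+r\xi$ has Jacobian $r^{m-n-1}\prod_i\abs{1-rk_i}$. With $t=1/r$, the area formula turns the two sums into integrals of
\[
t^{p-n-1}\prod_i\abs{t-k_i}
\]
over the unit normal bundle and over $0<t<k_1$, respectively $k_1^+<t<k_2$.

Restricting to $t<k_1/2$, the first $t$-integral is at least $(k_1^+/2)^p/(p-n)$. In the second one $\abs{t-k_i}\le2\abs{\Ao}$ and $t\le\abs A$, so it is at most $2^n\abs{\Ao}^n\abs A^{p-n}/(p-n)$. Since $\max\abs{F-a}\ge\max\{d_F/2,\abs{a-F(x_0)}\}$, the last term in \eqref{Morse} has integral at most
\[
\Vol(\mathbb S^{m-1})\,(d_F/2)^{n-p}\Big(\frac1m+\frac1{p-n}\Big).
\]
Multiplying by $p-n$ we obtain
\[
\int_\Sigma\int_{\abs\xi=1}(k_1^+)^p\lesssim\int_\Sigma\abs{\Ao}^n\abs A^{p-n}+d_F^{\,n-p}.
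\]
The constant stays bounded as $p\downarrow n$, so this holds for $p=n$ too. Now $k_1\ge H\cdot\xi-\abs{\Ao}$, whence $\abs A^p\lesssim\abs{\Ao}^p+\int_{\abs\xi=1}(k_1^+)^p$. Young's inequality concludes the proof. \qed

\subsection{Proof of proposition \ref{Straight}}
The analytic input is the following result \cite[Theorem 5]{BB}.

\begin{teo}[Bourgain--Brezis]\label{BBthm}
Let $n\ge2$. For every $1$-form $X\in W^{1,n}(\R^n)$ there is a $1$-form $Y_0$ with $dY_0=dX$ and $\norm{Y_0}_{L^\infty}+\norm{DY_0}_{L^n}\le C(n)\norm{dX}_{L^n}$.
\end{teo}

We need a smooth solution which also obeys $L^p$ estimates. We obtain it by a Lipschitz truncation, in the spirit of \cite{Liu}.

\begin{lemma}\label{Hodge}
For every smooth, compactly supported $1$-form $\xi$ on $\R^n$ there is a smooth $1$-form $Y$ with $dY=d\xi$ and
\[
\norm{DY}_{L^p}+\norm Y_{L^{p^*}}\lesssim\norm{d\xi}_{L^p}\qquad\text{for all }p\in(1,n].
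\]
\end{lemma}

\begin{proof}
We may assume $\eps:=\norm{d\xi}_{L^n}>0$. Let $X$ be the co-closed part of $\xi$ in the Hodge decomposition. By Calder\'on--Zygmund theory, for $1<s<\infty$ the form $X$ and all its derivatives lie in $L^s$, and $\norm{DX}_{L^s}\lesssim\norm{d\xi}_{L^s}$. Theorem \ref{BBthm} gives $f_0\in W^{2,n}_{\rm loc}$ with
\[
\norm{X-df_0}_{L^\infty}+\norm{D^2f_0}_{L^n}\lesssim\eps .
\]

The open set $O:=\{\cM\abs X>\eps\}$ has finite measure. Take a Whitney partition of unity $\{\zeta_j\}$ of $O$. Each $\zeta_j$ is supported in a cube $J_j\subset O$ of side $r_j$ comparable to $\dist(J_j,\R^n\setminus O)$, the cubes have bounded overlap, and $\abs{D^k\zeta_j}\lesssim r_j^{-k}$ for $k\le2$. Let $l_j$ be the affine function such that $f_0-l_j$ and its gradient have mean zero on $J_j$. Since a fixed dilate of $J_j$ is not contained in $O$,
\[
\abs{dl_j}\le\fint_{J_j}\abs X+C\eps\lesssim\eps .
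\]
By the Poincar\'e and Sobolev inequalities,
\[
\norm{f_0-l_j}_{L^\infty(J_j)}\lesssim r_j\eps,\qquad\norm{D^2(\zeta_j(f_0-l_j))}_{L^n}\lesssim\norm{D^2f_0}_{L^n(J_j)} .
\]
Hence $f:=\sum_j\zeta_j(f_0-l_j)$ converges in $W^{2,n}$ and $\norm{D^2f}_{L^n}\lesssim\eps$. Both $df$ and $D^2f$ vanish almost everywhere outside $O$, where $\abs X\le\eps$. On $O$,
\[
X-df=(X-df_0)+\sum_j\zeta_j\,dl_j-\sum_j(f_0-l_j)\,d\zeta_j .
\]
Thus $\norm{X-df}_{L^\infty}\lesssim\eps$. For $p<n$, the H\"older, maximal and Sobolev inequalities give
\[
\norm{D^2f}_{L^p}\lesssim\eps\abs O^{1/p^*}\lesssim\norm X_{L^{p^*}}\lesssim\norm{d\xi}_{L^p}.
\]
Choose $t$ so small that $\norm{X-X*\rho_t}_{L^\infty}\le\eps$ and set $Y:=X-d(f*\rho_t)$. The bounds for $DY$ and for $\norm Y_{L^\infty}$ follow. For $p<n$ we have $Y\in W^{1,p}$, and Sobolev's inequality bounds $\norm Y_{L^{p^*}}$.
\end{proof}

In the rest of this subsection constants may depend on $L$ and $\Lambda$.

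\subsubsection{Construction of $R$}
We deform $P$ into $Q$ by mollification and use parallel transport along the deformation. This adapts a device from the lifting theory of Sobolev maps; see \cite{BBM}.

Let $\varphi_a,\chi_a$ be given by lemma \ref{Atlas}(c) for $\Omega_3$. Put $Z:=P-Q$ and $Z^a:=\chi_aZ$. For $0\le t\le t_0\le\frac1{100}$ define
\[
Z_t:=\sum_aZ^a*\rho_t,\qquad M:=\sum_a\cM(\abs{Z^a}+\abs{DZ^a}).
\]
Each term is computed in its own chart and extended by zero. Then $Z_t$ is smooth in $(x,t)$, $Z_0=Z$ on $\Omega_3$, and $\norm M_{L^p}\lesssim\eta_p$ for all $p>1$. Bounding each convolution either by the maximal function or by H\"older's inequality,
\begin{equation}\label{Moll}
\abs{Z_t}+\abs{\partial_tZ_t}+\abs{\nabla Z_t}\lesssim\min\{M,\eta_n/t\}.
\end{equation}

Let $x\in\Omega_2$. Poincar\'e's inequality in the $a$-th chart gives
\[
\fint_{B(x,t)}\abs{Z^a-(Z^a*\rho_t)(x)}\lesssim\norm{DZ^a}_{L^n};
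\]
the left side vanishes if $x\notin\varphi_a(\B_{1/2})$. Summing over $a$,
\[
\dist(Q(x)+Z_t(x),\cG)\le\fint_{B(x,t)}\abs{Q(x)+Z_t(x)-P}\lesssim t+\eta_n .
\]
Let $\beta$ be a cutoff with $\beta=1$ on $[0,t_0/2]$ and $\beta(t_0)=0$. For $t\ge t_0/2$ we have $\abs{Z_t}\lesssim\eta_n/t_0$. We fix first $t_0$ and then $\bar\eta$ so small that $Q+\beta(t)Z_t$ stays in a fixed tubular neighbourhood of $\cG$ in the space of symmetric matrices. Let $P_t$ be its nearest point in $\cG$. On $\Omega_2$ we have $P_0=P$ and $P_{t_0}=Q$. Writing a dot for $\partial_t$, \eqref{Moll} gives
\begin{equation}\label{Pt}
\abs{\dot P_t}\lesssim\min\{M,\eta_n/t\},\qquad\abs{\nabla P_t}\lesssim1+\min\{M,\eta_n/t\}.
\end{equation}

Put $W:=[\dot P_t,P_t]$ and solve $\dot R_t=WR_t$ with $R_0=I$. The matrix $W$ is antisymmetric and $[W,P_t]=\dot P_t$. Hence $R_t\in SO(m)$ and $P_t=R_tPR_t^{-1}$. We take $R:=R_{t_0}$. By \eqref{Pt}, $\abs{R-I}\lesssim M$.

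To estimate $\nabla R$, let $W_i:=[\partial_iP_t,P_t]$ in local coordinates. We have $\partial_iW-\dot W_i=2[\dot P_t,\partial_iP_t]$ and $\partial_t(R_t^{-1}\partial_iR_t)=R_t^{-1}(\partial_iW)R_t$. Therefore
\[
\partial_t\big(R_t^{-1}\partial_iR_t-R_t^{-1}W_iR_t\big)=R_t^{-1}\big(2[\dot P_t,\partial_iP_t]-[W_i,W]\big)R_t .
\]
The right side is $\lesssim\abs{\dot P_t}\abs{\nabla P_t}$. Since $\int_0^\infty\min\{M,\eta_n/t\}^2dt=2\eta_nM$, its integral over $[0,t_0]$ is $\lesssim M$. The boundary terms satisfy
\[
\abs[\big]{R^{-1}[\partial_iQ,Q]R-[\partial_iP,P]}\lesssim\abs{R-I}+\abs Z+\abs{\nabla Z}\lesssim M .
\]
So $\abs{\nabla R}\lesssim M$, and \eqref{StrR} holds on $\Omega_2$.

\subsubsection{Construction of $v$}
Let $1<p\le n$ and $\xi:=(R-I)\,dF$. Then $\nabla\xi=\nabla R\,dF+(R-I)A$, and $\abs A\le\Lambda+\abs{\nabla Z}$ by \eqref{dP}. With \eqref{StrR} this gives
\[
\norm\xi_{W^{1,p}(\Omega_2)}\lesssim\eta_p .
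\]
Now let $\varphi_a,\chi_a$ be given by lemma \ref{Atlas}(c) for $\Omega_0$. These charts have image in $\Omega_2$. The exterior derivative involves no Christoffel symbols, so $\norm{d(\chi_a\xi)}_{L^p}\lesssim\eta_p$ in the $a$-th chart. Lemma \ref{Hodge}, applied to each component, gives smooth $Y_a$ and $f_a$, independent of $p$, with
\[
\chi_a\xi=Y_a+df_a,\qquad\int_{\B_1}f_a=0,\qquad\norm{DY_a}_{L^p}+\norm{Y_a}_{L^{p^*}}\lesssim\eta_p .
\]

All norms below are taken on $\B_1$. We have $\norm{df_a}_{L^p}\lesssim\eta_p$. Sobolev's inequality for $R-I$ also gives $\norm{df_a}_{L^{2n}}\lesssim\eta_n$. Hence $\norm{f_a}_{L^{p^*}}\lesssim\eta_p$, including the case $p=n$. Moreover
\[
\norm{\nabla Y_a}_{L^p}\lesssim\norm{DY_a}_{L^p}+\norm\Gamma_{L^n}\norm{Y_a}_{L^{p^*}}\lesssim\eta_p ,
\]
so $\nabla^2f_a=\nabla(\chi_a\xi)-\nabla Y_a$ has $L^p$-norm $\lesssim\eta_p$.

Fix $\zeta\in C_c^\infty(\B_1)$ equal to $1$ on $\B_{1/4}$. Put $\zeta_a:=\zeta\circ\varphi_a^{-1}$ and
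\[
v:=F+\sum_a\zeta_af_a .
\]
Since $\norm{f_a\nabla^2\zeta_a}_{L^p}\lesssim(1+\norm\Gamma_{L^n})\norm{f_a}_{L^{p^*}}$, we obtain \eqref{StrW}. On $\Omega_0$,
\[
dv-R\,dF=\sum_a(f_a\,d\zeta_a-\zeta_aY_a),
\]
and the $L^\infty$ bounds for $f_a$ and $Y_a$ give \eqref{StrInf}. \qed

\subsection{Proof of theorem \ref{Charts}}
Proposition \ref{Straight} makes a large chart out of small ones.

\begin{lemma}\label{Improve}
Suppose that $B(y,10)$ is $(1,\frac1{10})$-regular and that $\eps:=\norm A_{L^n(B(y,12))}$ is small in terms of $n$ and $m$. Then there is a $(4,C\eps)$-chart at $y$, with $C=C(n,m)$.
\end{lemma}

\begin{proof}
By \eqref{dP} and lemma \ref{Atlas}(c), $P$ is within $C\eps$ of a constant matrix in $L^n(B(y,10))$. That matrix is within $C\eps$ of some value $Q\in\cG$ of $P$. We apply proposition \ref{Straight} with this constant $Q$ and $L=5$. Identify the range of $Q$ with $\R^n$ and put $w:=Q(v-v(y))$. Since $QR\,dF=R\,dF$ is isometric, on $B(y,5)$ we have
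\[
\norm{w^*I-g}_{L^\infty}+\norm{\nabla^2w}_{L^n}\lesssim\eps .
\]
So $w$ is a local diffeomorphism. Every segment from $0$ of length less than $4$ lifts through $w$ to a curve from $y$ of length less than $4.5$. The endpoints of the lifts define a smooth map $\varphi\colon\B_4\to B(y,5)$, the exponential map of the flat metric $w^*I$. It satisfies $w\circ\varphi=\id$, so it is an embedding and $\abs{\varphi^*g-I}\lesssim\eps$. In these coordinates $\Gamma^k_{ij}=-\nabla^2_{ij}w^k$. Hence $\partial_{ij}F=A_{ij}+\Gamma_{ij}^k\partial_kF$ has $L^n$-norm $\lesssim\eps$.
\end{proof}

We conclude by a point selection, as in Anderson's treatment of the harmonic radius \cite{And}. Dilate so that $r=4$. Let $\varrho(y)$ be the supremum of the numbers $r'$ for which there is an $(r',\frac1{10})$-chart at $y$. Since $F$ is smooth, $\varrho$ has a positive lower bound on compact sets. Thus
\[
\mu:=\inf_{y\in B(x,24)}\frac{\varrho(y)}{24-\dist(x,y)}>0 .
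\]
Suppose that $\mu<\frac1{10}$. Choose $y$ such that $\varrho(y)<\frac43\mu t$, where $t:=24-\dist(x,y)$. On $B(y,t/2)$ we have $\varrho>\mu t/3$. Dilate so that $\mu t/3$ becomes $1$. Then $t/2$ becomes larger than $15$, so lemma \ref{Improve} applies at $y$. For small $\eps_0$ it gives $\varrho(y)\ge4$, whereas $\varrho(y)<4$ by the choice of $y$.

Hence $\mu\ge\frac1{10}$, and $B(x,10)$ is $(1,\frac1{10})$-regular at the original scale. Lemma \ref{Improve} gives the required chart. The last assertion of the theorem follows from lemma \ref{Atlas}(b). \qed

\begin{proof}[Proof of corollary \ref{Graphs}]
Let $f\in W^{2,n}_{\rm loc}(\R^n)$ and let $f_j$ be its mollifications, which converge locally uniformly. On the graph of $f_j$ we have $\abs A^n\,dV\le\abs{D^2f_j}^n\,dy$. So theorem \ref{Charts} applies above any given point, with a radius independent of $j$. A subsequence of the resulting maps converges to a bi-Lipschitz map from a ball into the graph of $f$. Its image is open in the graph, by invariance of domain.
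\end{proof}

\subsection{Proof of proposition \ref{Mean}}
We compare $H$ with the elements of the vector space
\[
V:=\{\ell=b-\kappa F:\ b\in\R^m,\ \kappa\in\R\}.
\]

\subsubsection{The local estimate}
The next lemma is the constant coefficient model. It is proved in section \ref{Comp}.

\begin{lemma}\label{Flat}
Let $J\subset\R^n$ be a cube, let $1<s<\infty$, and let $\theta\colon\R^n\to\R^m$ be linear with $\abs{\theta^T\theta-I}\le\frac12$. Suppose that smooth maps $U$, $h$, $E_i$ on $\bar J$ satisfy
\[
\partial_iU=h\odot\theta e_i+E_i,\qquad i=1,\dots,n .
\]
Then there is an affine map $l(y)=b-\kappa\,\theta y$ with $\norm{h-l}_{L^s(J)}\lesssim\norm E_{L^s(J)}$.
\end{lemma}

We transfer it to a chart through the sharp maximal function, as in \cite{Iwa}. Let $K$ be the cube $(-10\tau,10\tau)^n\subset\B_{1/2}$.

\begin{lemma}\label{Local}
Let $1<p<\infty$. If $\eps$ is small in terms of $n,m,p$, then in every $(1,\eps)$-chart
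\[
\min_{\ell\in V}\norm{H-\ell}_{L^p(K)}\lesssim\norm{\Ao}_{L^p(K)} .
\]
\end{lemma}

\begin{proof}
Let $\ell=b-\kappa F$ minimize $\norm{H-\ell}_{L^1(K)}$ over $V$. Put $h:=H-\ell$ and $U:=P-b\odot F+\kappa F\otimes F$. By \eqref{dP},
\[
\abs{\partial_iU-h\odot\partial_iF}\lesssim\abs{\Ao}.
\]
Fix $1<p_1<p_2<p$. For a dyadic subcube $J$ of $K$ set
\[
e(J):=\Big(\fint_J\abs{\Ao}^{p_2}\Big)^{1/p_2}+\eps\Big(\fint_J\abs h^{p_2}\Big)^{1/p_2}.
\]
We freeze $DF$ at $\theta_J$. By lemma \ref{Atlas}(b) and H\"older's inequality, the error $E_i:=\partial_iU-h\odot\theta_Je_i$ satisfies $(\fint_J\abs E^{p_1})^{1/p_1}\lesssim e(J)$. Lemma \ref{Flat} gives $l_J(y)=b_J-\kappa_J\theta_Jy$ with
\begin{equation}\label{Aff}
\fint_J\abs{h-l_J}\lesssim e(J).
\end{equation}

For $J=K$ we have $\abs{\kappa_K}\lesssim\fint_K\abs h+e(K)$. By lemma \ref{Atlas}(b), $l_K$ differs from an element of $V$ by at most $C\eps\abs{\kappa_K}\lesssim e(K)$. The minimality of $\ell$ then yields
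\begin{equation}\label{Top}
\fint_K\abs h\lesssim e(K).
\end{equation}

Fix an integer $k\ge1$. Let $J'$ be a dyadic cube of generation at least $k$, and let $J$ be its $k$-th ancestor. As $l_J$ is affine, $\osc_{J'}l_J\lesssim2^{-k}\fint_J\abs{l_J}$. So \eqref{Aff} gives
\[
\fint_{J'}\abs[\Big]{h-\fint_{J'}h}\lesssim2^{nk}e(J)+2^{-k}\fint_J\abs h .
\]
For the cubes of earlier generations the same bound holds with $J=K$, by \eqref{Top}. Let $h^\#$ be the dyadic sharp function of $h$ relative to $K$, that is, the supremum of the left side over the cubes containing a given point. With all functions extended by zero outside $K$, we have shown that
\[
h^\#\lesssim2^{nk}\Big[(\cM\abs{\Ao}^{p_2})^{1/p_2}+\eps(\cM\abs h^{p_2})^{1/p_2}\Big]+2^{-k}\cM\abs h .
\]
The Fefferman--Stein inequality \cite{FS} on a cube states that $\norm{h-\fint_Kh}_{L^p(K)}\lesssim\norm{h^\#}_{L^p(K)}$. Together with \eqref{Top} and the maximal inequality, it gives
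\[
\norm h_{L^p(K)}\lesssim2^{nk}\norm{\Ao}_{L^p(K)}+(2^{nk}\eps+2^{-k})\norm h_{L^p(K)} .
\]
We choose $k$ large and then $\eps$ small, and absorb the last term.
\end{proof}

\subsubsection{Conclusion}
Fix $\eps_1\le\frac1{10}$ so small that lemma \ref{Local} holds with exponents $n$ and $p$, and that $F$ is $2$-bi-Lipschitz in every $(1,\eps_1)$-chart. Put $\eps_2:=\min\{\eps_0,\eps_1/C_0\}$.

We have $\norm A_{L^n(\Sigma)}>\eps_0$. Otherwise theorem \ref{Charts} would give arbitrarily large charts, which is impossible since the volume is finite. Geodesic spheres are null sets, so $\norm A_{L^n(B(x,r))}$ is continuous in $(x,r)$. We can therefore drop \eqref{Norm} for the moment and dilate $F$ so that, for some $x_0$,
\begin{equation}\label{Scale}
\max_x\norm A_{L^n(B(x,6))}=\norm A_{L^n(B(x_0,6))}=\eps_2 .
\end{equation}
By theorem \ref{Charts}, $\Sigma$ is $(1,\eps_1)$-regular.

For $\ell=b-\kappa F$ write $[\ell]_z:=\abs{\ell(z)}+\abs\kappa$. Since $F$ is bi-Lipschitz in the chart at $z$, and $1$-Lipschitz on $\Sigma$,
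\begin{equation}\label{Equiv}
[\ell]_z\lesssim\norm\ell_{L^1(B(z,\tau))},\qquad\abs[\big]{[\ell]_z-[\ell]_{z'}}\le\abs\kappa\dist(z,z').
\end{equation}
Let $L\ge6$ and $s\in\{n,p\}$. Cover $B(x_0,L+1)$ as in lemma \ref{Atlas}(c), and let $\ell_a\in V$ be given by lemma \ref{Local} in the $a$-th chart. If $\dist(x_a,x_{a'})\le3\tau$, then $B(x_{a'},\tau)\subset\varphi_a(K)\cap\varphi_{a'}(K)$, so $[\ell_a-\ell_{a'}]_{x_{a'}}\lesssim\delta_s$. Adding along chains and using \eqref{Equiv}, we find $\ell\in V$ with
\begin{equation}\label{Patch}
\norm{H-\ell}_{L^s(B(x_0,L+1))}\le C_L\,\delta_s .
\end{equation}

We claim that $\Sigma=B(x_0,L)$ if $L$ is large in terms of $n,m,p$ and $\bar\delta$ is small in terms of $n,m,p,L$. Take $\ell=b-\kappa F$ as in \eqref{Patch} with $s=n$. For small $\bar\delta$, \eqref{Scale} and proposition \ref{Total} give
\[
[\ell]_{x_0}\ge c_1>0,\qquad\norm\ell_{L^n(B(x_0,L+1))}\lesssim1,
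\]
with constants independent of $L$. If the claim fails, there are points $z_j$ at distance $2j$ from $x_0$, for all integers $0\le j\le L/2$. The balls $B(z_j,\tau)$ are disjoint, so by \eqref{Equiv}
\[
\sum_{0\le j\le L/2}[\ell]_{z_j}^n\le C_1,
\]
with $C_1$ independent of $L$. In particular $\abs\kappa\le(2C_1/L)^{1/n}$. By \eqref{Equiv} again, $[\ell]_{z_j}\ge c_1/2$ whenever $j\abs\kappa\le c_1/4$. The number of such indices tends to infinity with $L$, which contradicts the bound on the sum. The claim is proved, and we fix $L$.

Now $\Vol(\Sigma)$ is bounded above and below. So is $\fint\abs{F-\fint F}^2$, by the diameter bound and \eqref{Equiv}. Returning to \eqref{Norm} thus involves a dilation by a controlled factor. This proves the assertions on charts and diameter, and \eqref{Patch} holds on all of $\Sigma$. Finally, $\Delta F=nH$ gives $\fint H=0$ and $\fint H\cdot F=-1$. For $\ell=b-\kappa F$ as in \eqref{Patch}, it follows from \eqref{Norm} that
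\[
\abs b=\abs[\Big]{\fint(H-\ell)}\lesssim\delta_s,\qquad\abs{\kappa-1}=\abs[\Big]{\fint(H-\ell)\cdot F}\lesssim\delta_s .
\]
Hence $\norm{H+F}_{L^s}\lesssim\delta_s$. \qed

\subsection{Proof of the computational lemmas}\label{Comp}

\begin{proof}[Proof of lemma \ref{Atlas}]
(a) The chart changes lengths by a factor between $0.94$ and $1.05$, and $\Gamma^k_{ij}\partial_kF$ is the tangential part of $\partial_{ij}F$.

(b) The first term is bounded by the Sobolev--Poincar\'e inequality, since $\norm{D^2F}_{L^n}\le\eps$. The second is bounded by Morrey's inequality, using $t=2n$. For the third, $\theta_J$ is within $C\eps$ of some value of $DF$, and $DF^TDF=\varphi^*g$. Given $y,y'\in\B_1$, take for $J$ the part of $\B_1$ within distance $\abs{y-y'}$ from $y$. Then
\[
\abs[\big]{\abs{F(y)-F(y')}-\abs{y-y'}}\lesssim\eps\abs{y-y'}.
\]

(c) Let $\{x_a\}$ be a maximal $\tau$-separated subset of $\Omega$ containing $x_0$. By (a) and a comparison of volumes, each $x_a$ has at most $C(n)$ of these points within distance $3\tau$. Following a minimizing geodesic, we join each $x_a$ to $x_0$ in at most $L/\tau+2$ steps of length at most $3\tau$. This bounds the number of points.

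Take a fixed cutoff with values in $[0,1]$, equal to $1$ on $\B_{1/8}$ and supported in $\B_{1/4}$. Let $\beta_a$ be its copy in the $a$-th chart, and put $\chi_a:=\beta_a\prod_{a'<a}(1-\beta_{a'})$. These functions have the stated properties. Consecutive charts of a chain overlap in a ball of radius $\tau$. By the Euclidean Poincar\'e inequality, the means of $f$ on them differ by at most $C\norm{\nabla f}_{L^s(B(x_0,L+2))}$, and the last inequality follows.
\end{proof}

\begin{proof}[Proof of lemma \ref{Flat}]
By scaling, $J$ is a unit cube. By a linear change of coordinates in $\R^m$ we may assume $\theta e_i=e_i$. Write $f\equiv f'$ when $f-f'$ is a fixed linear combination of first derivatives of the entries of $E$. For $i\ne j$, the $(k,i)$ entry of the identity $\partial_j\partial_iU=\partial_i\partial_jU$ reads, without summation,
\[
(1+\delta_{ki})\,\partial_jh^k\equiv\delta_{kj}\,\partial_ih^i .
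\]
Since $n\ge2$, we get $\partial_jh^k\equiv0$ for $k\ne j$, and $\partial_jh^j\equiv\mu:=\partial_1h^1$ for all $j\le n$. That is,
\[
\norm{Dh-\mu\theta}_{W^{-1,s}}\lesssim\norm E_{L^s}.
\]
Given $j$, choose $i\neq j$. Up to second derivatives of $E$, the function $\partial_j\mu$ equals $\partial_i\partial_jh^i$, which is itself a combination of such derivatives. Hence $\norm{D\mu}_{W^{-2,s}}\lesssim\norm E_{L^s}$.

We now use Ne\v cas' inequality on a cube,
\[
\min_c\norm{f-c}_{W^{k,s}}\lesssim\norm{Df}_{W^{k-1,s}},\qquad k\in\{-1,0\},
\]
which is dual to Bogovski\u\i's theorem on the divergence equation \cite[Section III.3]{Gal}. With $k=-1$ it gives $\kappa\in\R$ such that $\norm{\mu+\kappa}_{W^{-1,s}}\lesssim\norm E_{L^s}$. So $\norm{D(h+\kappa\,\theta y)}_{W^{-1,s}}\lesssim\norm E_{L^s}$, and the case $k=0$ completes the proof.
\end{proof}

\end{document}
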